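# On Monotonicity of Gaussian Energies and Crystallization for All Lennard-Jones Potentials in the Plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X\subset\mathbb R^2$ be finite, and let $\varrho_X(\alpha)$ be the density of the hexagonal lattice that has the same energy per particle as $X$ for the potential $e^{-\alpha r^2}$. We prove that $\varrho_X$ is increasing in $\alpha$. We deduce that a hexagonal lattice minimizes the energy per particle among all planar configurations for
$$r^{-2s_1}-b\,r^{-2s_2},\qquad s_1>s_2>1,\quad b>0.$$
We find the ground state energy at every density and show that minimizers are asymptotically hexagonal. This settles the planar crystallization conjecture, in its bulk zero-temperature form, for all Lennard-Jones exponents. The proof covers every potential whose inverse Laplace transform in $r^2$ changes sign once, from negative to positive, including the Morse potential.

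## 1. Introduction and statement of main results

For a set $X$ of $N\ge2$ points in the plane and a lattice $L$, the energies per particle are
$$\mathcal E_V(X)=\frac1N\sum_{x\ne y\in X}V(|x-y|^2),\qquad E_V(L)=\sum_{\lambda\in L\setminus\{0\}}V(|\lambda|^2).$$
The standard model with both repulsion and attraction is the Lennard-Jones potential
$$V(t)=t^{-s_1}-b\,t^{-s_2},\qquad s_1>s_2>1,\quad b>0. \tag{1.1}$$

Much is known when only lattices compete. Montgomery [Mo] proved that the hexagonal lattice minimizes every Gaussian energy at fixed density. For $(s_1,s_2)=(6,3)$, Luo and Wei [LW1] determined the optimal lattice at every density, confirming a conjecture of Bétermin [B1]. They have since treated three-dimensional lattices [LW2]. When the density is free, Bétermin and Petrache [BP] conjectured that the hexagonal lattice is optimal for all exponents, and some cases were proved in [B2].

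These works assume that the particles form a lattice. The question behind them is whether they do.

**Conjecture 1.1** (planar crystallization; see Blanc and Lewin [BL]). *For the potential (1.1), the minimizers of $\mathcal E_V$ among all configurations form a hexagonal lattice in the limit $N\to\infty$.*

Gardner and Radin [GR] treated the classical exponents on the line. In the plane, Heitmann and Radin [HR] proved crystallization for sticky disks, and Theil [Th] for potentials with a sufficiently narrow well. For completely monotone potentials at fixed density, the optimality of the hexagonal lattice was conjectured by Cohn and Kumar [CK] and proved recently in [O1, O2], after the results of [CKMRV] in dimensions 8 and 24. See also [FP, MS]. Those potentials are purely repulsive, and the inequalities for $t^{-s_1}$ and $t^{-s_2}$ cannot be subtracted.

Let $\Lambda_\rho$ be the hexagonal lattice of density $\rho$, and put $e_V(\rho)=E_V(\Lambda_\rho)$. Fix a convex body $\Omega$ of area one. Set $\Omega_{N,\rho}=\sqrt{N/\rho}\,\Omega$ for $\rho>0$, and $\Omega_{N,0}=\mathbb R^2$. Define
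$$\mathcal M_V(N,\rho)=\inf\{\mathcal E_V(X):X\subset\Omega_{N,\rho},\ |X|=N\}.$$

A sequence $X_N$ is *asymptotically hexagonal with density $\rho$* if, for all $R,\eta>0$, all but $o(N)$ points $x\in X_N$ have the following property. There are a congruent copy $L$ of $\Lambda_\rho$ and a bijection, moving points by less than $\eta$, between a subset of $X_N$ containing $X_N\cap B(x,R)$ and a subset of $L$ containing $L\cap B(x,R)$.

Write $\zeta(s)=\sum_{\lambda\in\Lambda_1\setminus\{0\}}|\lambda|^{-2s}$ for the hexagonal Epstein zeta function.

**Theorem 1.1.** *Let $V$ be any potential (1.1), so that $e_V(\rho)=\zeta(s_1)\rho^{s_1}-b\zeta(s_2)\rho^{s_2}$, and put*
$$\rho_*=\Big(\frac{b\,s_2\,\zeta(s_2)}{s_1\,\zeta(s_1)}\Big)^{1/(s_1-s_2)}.$$

1. *Every finite $X\subset\mathbb R^2$ satisfies $\mathcal E_V(X)\ge e_V(\rho_*)$.*
2. *For every $\rho\ge0$, $\ \lim_{N\to\infty}\mathcal M_V(N,\rho)=e_V(\max\{\rho,\rho_*\})$.*
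3. *Every sequence $X_N\subset\Omega_{N,\rho}$ whose energy tends to this limit is asymptotically hexagonal with density $\max\{\rho,\rho_*\}$.*

Only one feature of (1.1) is needed. Call $V$ *admissible* if $V(t)=\int_{(0,\infty)}e^{-\alpha t}\,d\nu(\alpha)$, where $\int(1+\alpha^{-1})e^{-\alpha t}\,d|\nu|<\infty$ for all $t>0$, and for some $\alpha_0>0$,
$$\nu\le0\text{ on }(0,\alpha_0),\qquad \nu\ge0\text{ on }(\alpha_0,\infty),\qquad \nu\text{ is not concentrated at }\alpha_0.$$

**Theorem 1.2.** *Let $V$ be admissible. Then $\mathcal E_V(X)\ge\inf e_V$ for every finite $X$, and for every $\rho\ge0$,*
$$\lim_{N\to\infty}\mathcal M_V(N,\rho)=\inf\{e_V(\rho'):\rho'\ge\rho,\ \rho'>0\}.$$
*If this infimum is attained at $\rho_1$, then every sequence $X_N\subset\Omega_{N,\rho}$ whose energy tends to it is asymptotically hexagonal with density $\rho_1$.*

Both theorems rest on a monotonicity formula. Let $\gamma_\alpha(t)=e^{-\alpha t}$, and define $\varrho_X(\alpha)>0$ by
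$$\mathcal E_{\gamma_\alpha}(X)=e_{\gamma_\alpha}(\varrho_X(\alpha)).$$

**Theorem 1.3.** *For every finite $X\subset\mathbb R^2$ with at least two points, $\varrho_X$ is strictly increasing on $(0,\infty)$.*

**Remark 1.1.** At density one and $(s_1,s_2)=(6,3)$, the best lattice is hexagonal up to $b\approx2.946$, and then rhombic, square and rectangular [LW1]. Among all configurations, $\Lambda_1$ is optimal exactly when $b\le2\zeta(6)/\zeta(3)\approx1.22$. For larger $b$, a denser hexagonal crystal coexists with vacuum.

**Remark 1.2.** The Morse potential $e^{-2k(r-1)}-2e^{-k(r-1)}$ is admissible for every $k>0$, since
$$e^{-k\sqrt t}=\frac k{2\sqrt\pi}\int_0^\infty\alpha^{-3/2}e^{-k^2/4\alpha}e^{-\alpha t}\,d\alpha.$$
It therefore crystallizes for $k>\log8$. For $k<\log 8$ its integral over the plane is negative, and the energy per particle is unbounded below.

**Remark 1.3.** Varying $b$ in Theorem 1.1(1) gives a sharp inequality between Riesz energies: for every finite $X$, the quantity $(\mathcal E_{t^{-s}}(X)/\zeta(s))^{1/s}$ is nondecreasing in $s>1$. Theorem 1.2 for a single Gaussian recovers, by Fatou's lemma, the universal optimality proved in [O1, O2]. We use no result of those papers.

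Theorem 1.3 reduces to crystallization for the family $(c-t)e^{-\alpha t}$. We split each member as $U+\widehat G_*$, where $G_*\ge0$ vanishes on the lattice and $U$ is a potential to which a geometric argument applies. The geometric argument tolerates errors at distant shells. For this reason, a fixed polynomial identity of degree fifteen can replace the infinite coupled interpolation problem of [O1, O2].

Several ingredients are due to others. Positive definite auxiliary functions and Laguerre polynomials with forced double roots come from [CE, CK, CM]. Bond counting follows [HR, DF], and the comparison of distant pairs with nearest neighbours follows the idea of [Th]. Periodic supersets of the hexagonal norms appear in [Sa]. The damped sine products with poles in Section 5, and their spectral representation, are used in [O1, O2].

Section 2 states the key inequality, and Section 3 proves the geometric criterion. Sections 4 and 5 construct the splitting, Section 6 verifies the criterion, and Section 7 proves the main theorems. One step, Lemma 4.1, is a numerical table obtained from two fixed $5\times5$ linear systems; the Appendix describes it. All other constants come from evaluating the expressions given in the text.

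## 2. Preliminaries

Let $\omega=e^{i\pi/3}$, $\Lambda=\mathbb Z+\mathbb Z\omega$, and
$$a=2\pi/\sqrt3=3.6275987\ldots$$
A *norm* is a number $|\lambda|^2$ with $\lambda\in\Lambda$. No norm is $2$ modulo $3$ or modulo $4$, so all norms lie in
$$\mathcal N=\{0,1,3,4,7,9\}+12\mathbb Z.$$
Put $\mathcal S=\{k+l\omega:k\ge1,\ l\ge0\}\setminus\{1\}$. For $\lambda=k+l\omega\in\mathcal S$ we write $n=|\lambda|^2$ and $m=k+l$. Thus
$$\sum_\Lambda F:=\sum_{\lambda\in\Lambda}F(|\lambda|^2)=F(0)+6F(1)+6\sum_{\mathcal S}F(n).$$
A prime on a sum omits the origin.

We use the involutive Fourier transform
$$\widehat F(|y|^2)=\frac a\pi\int_{\mathbb R^2}F(|x|^2)e^{-2ia\,x\cdot y}\,dx,$$
which sends $e^{-zt}$ to $(a/z)e^{-a^2t/z}$ when $\operatorname{Re}z>0$. Poisson summation and its derivative under dilation give
$$\sum_\Lambda F=\sum_\Lambda\widehat F,\qquad \mathfrak p(F):=\sum_\Lambda tF'(t)=-\sum_\Lambda\big(\widehat F+t\widehat F'\big). \tag{2.1}$$

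**Lemma 2.1.** *If $G(|x|^2)$ is a nonnegative Schwartz function vanishing on $\Lambda$, then $\mathcal E_{\widehat G}(X)\ge E_{\widehat G}(\Lambda)$.*

*Proof.* Positive definiteness gives $\mathcal E_{\widehat G}(X)\ge-\widehat G(0)$. By (2.1), $-\widehat G(0)=E_{\widehat G}(\Lambda)$. ∎

We next measure the defects of $X$. Call two points *close* if their squared distance is at most $0.6$. While a close pair remains, delete a point with the largest number of close points, breaking ties by a fixed rule. Let $X^\circ$ be the remaining set and $N^\circ=|X^\circ|$.

A *bond* is an ordered pair $(x,y)$ in $X^\circ$ whose *strain* $\varepsilon(x,y)=|x-y|^2-1$ lies in $[-\frac18,\frac18]$. A *cell* is a triangle whose three sides are bonds. A bond is a *flag* if it has a cell on its left. Let $\partial$ be the number of bonds that are not flags, and put
$$D=6N^\circ-\#\{\text{bonds}\},\qquad S=\sum_{\text{bonds}}\varepsilon^2,\qquad \mathcal D(X)=N-N^\circ+D+S.$$

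**Lemma 2.2.** *The bonds form a plane graph, and cells are faces. Moreover $D\ge6$ and $\partial\le2D$. If $\mathcal D(X_N)=o(N)$, then $X_N$ is asymptotically hexagonal with density $2/\sqrt3$.*

*Proof.* Since $2\cdot0.6>9/8$, no point of $X^\circ$ sees a bond at an angle of $\pi/2$ or more. Hence bonds do not cross, and bonds and cells contain no further points of $X^\circ$.

Consider a connected component with $v\ge3$ vertices and $e$ edges. Euler's formula gives $\sum_{\text{faces}}(\deg-3)=3v-e-6$. Every face other than a cell has degree at least $4$, except possibly the outer one. So the component contributes at most $4(3v-e-6)+3$ to $\partial$, and $6v-2e\ge12$ to $D$. For $v=1$ and $v=2$, the contributions to $(\partial,D)$ are $(0,6)$ and $(2,10)$.

For the last assertion, fix $R$ and a small $\eta'>0$. Call a point bad if it is deleted, isolated, or an endpoint of a bond that is not a flag or has $|\varepsilon|>\eta'$. There are $o(N)$ bad points. Since $X^\circ$ is separated, all but $o(N)$ points $x$ are farther than $R+3$ from all of them.

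For such $x$, the cells tile $B(x,R+1)$ edge to edge, and their vertices are the only points of $X_N$ there. As $\eta'\to0$, these tilings converge, up to rigid motions, to the tiling by unit equilateral triangles. ∎

Finally, set
$$\theta(\alpha)={\sum_\Lambda}'e^{-\alpha t},\qquad J(\alpha)=-\alpha\theta'(\alpha),\qquad V_\alpha(t)=\frac\partial{\partial\alpha}\frac{e^{-\alpha t}}{J(\alpha)}.$$
Since $\mathfrak p(\gamma_\alpha)=-J(\alpha)$, we have $\mathfrak p(V_\alpha)=0$. Sections 3–6 prove the following inequality.

**Theorem 2.1.** *There is a function $c(\alpha)>0$, bounded away from zero on compact subsets of $(0,\infty)$, such that every finite $X$ satisfies*
$$\mathcal E_{V_\alpha}(X)\ge E_{V_\alpha}(\Lambda)+c(\alpha)\,\mathcal D(X)/N.$$

## 3. A geometric criterion for crystallization

The result of this section is the following.

**Proposition 3.1.** *Let $U\in C^1[0,\infty)$ satisfy $\mathfrak p(U)=0$ and the following conditions.*

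* **(U1)** *$U\ge-1.3\cdot10^{-4}$ everywhere, $U\ge0$ outside $[\frac78,\frac98]$, and $U\ge2.4\cdot10^{-3}$ on $[0,0.6]$.*
* **(U2)** *$U(1)\le-1.04\cdot10^{-4}$, and $U(t)\ge U(1)+U'(1)(t-1)+0.011(t-1)^2$ on $[\frac78,\frac98]$.*
* **(U3)** *For each norm $n\ge3$ there is $K_n>0$ such that the parabola*
$$\Gamma_n(t)=U(n)+U'(n)(t-n)-K_n(t-n)^2$$
*satisfies $\Gamma_n\le0$ on $[0,\frac98]$ and $\Gamma_n\le U$ on $(\frac98,\infty)$. With $M_n=\max\Gamma_n$,*
$$\begin{aligned}
A_1&:=\sum_{\mathcal S}(4m-1)U(n)\le8\cdot10^{-5},\\
A_2&:=\sum_{\mathcal S}\big[n^2K_n+(n-m)^2(1.6K_n+47M_n)\big]\le8\cdot10^{-3},\\
A_3&:=\sum_{\mathcal S}n\sqrt{4m-2}\,|U'(n)|\le3\cdot10^{-4}.
\end{aligned}$$

*Then $\mathcal E_U(X)\ge E_U(\Lambda)+10^{-5}\,\mathcal D(X)/N$ for every finite $X$.*

We need three lemmas on $X^\circ$. Identify a flag with a positively oriented cell $(x,y,z)$. The *rotation* $(x,y,z)\mapsto(y,z,x)$ permutes the flags. The *flip* $(x,y,z)\mapsto(y,x,z')$ is injective and is undefined for at most $\partial$ flags. Cells are acute, so their altitudes are at least $h_*$, where
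$$h_*^2=\tfrac78-\tfrac14\cdot\tfrac98=\tfrac{19}{32}.$$

**Lemma 3.1.** *When the flip of $f=(x,y,z)$ is defined, put $j(f)=z+z'-x-y$. Then $\sum_f|j(f)|^2\le4.8\,S$.*

*Proof.* Let $p=z-z'$ and $q=y-x$. Then
$$j\cdot(p+q)=\varepsilon(z,x)-\varepsilon(z',y),\qquad j\cdot(p-q)=\varepsilon(y,z)-\varepsilon(x,z').$$
So $(j\cdot p)^2+(j\cdot q)^2$ is at most the sum of the squares of these four strains.

We have $|q|^2\ge\frac78$ and $|p|^2\ge4h_*^2=\frac{19}8$. Also $|p\cdot q|\le\frac14$, because $2p\cdot q$ is a signed sum of the four strains. The least eigenvalue of the Gram matrix of $p,q$ is therefore at least $\frac{13}8-\frac{\sqrt{10}}4>\frac56$. When we sum over $f$, each bond occurs at most four times. ∎

Fix $\lambda=k+l\omega\in\mathcal S$. Perturb the segment $[0,\lambda]$ generically so that it starts inside the triangle $(0,1,\omega)$. Let it end inside $(\lambda,\lambda-1,\lambda-\omega)$ if $l\ge1$, and inside $(\lambda-1,\lambda,\lambda-1+\omega)$ if $l=0$. It traverses a strip of lattice triangles $\Delta_0,\dots,\Delta_c$, with $c\le2m-2$.

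As the perturbation tends to zero, the three families of lattice lines are crossed at the times
$$i/\mu,\qquad 0<i<\mu,\quad \mu=k,\ l,\ k+l. \tag{3.1}$$
Let $\vartheta_i\ge0$ be the limiting time spent in $\Delta_i$, so that $\sum\vartheta_i=1$.

Given a flag $f=(x,y,z)$, map $(0,1,\omega)$ to $(x,y,z)$ and continue along the strip by rotations and flips. Let $F_\lambda$ be the set of flags for which this succeeds. Each flip fails for at most $\partial$ starting flags, so
$$\#\{\text{bonds}\}-|F_\lambda|\le(c+1)\partial\le(4m-2)D. \tag{3.2}$$

For $f\in F_\lambda$, let $v_i$ be the image of $\lambda$ under the linear part of the affine map on $\Delta_i$. Put $\bar v=\sum\vartheta_iv_i$. The vertex $\lambda$ is mapped to the point $x+\bar v$ of $X^\circ$, and
$$|\bar v|^2=n+n\sigma_f-\mathrm{Var}_f, \tag{3.3}$$
where
$$\sigma_f=\sum_i\vartheta_i\Big(\frac{|v_i|^2}n-1\Big),\qquad \mathrm{Var}_f=\sum_i\vartheta_i|v_i-\bar v|^2.$$

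**Lemma 3.2.** *With sums over $f\in F_\lambda$,*
$$\sum\sigma_f^2\le S,\qquad \Big|\sum\sigma_f-\sum_{\text{bonds}}\varepsilon\Big|\le\sqrt{(4m-2)DS}.$$
*Both $\sum|\bar v-v_0|^2$ and $\sum\mathrm{Var}_f$ are at most $4.8(n-m)^2S$.*

*Proof.* A quadratic form on the plane is determined by its values in three directions. Hence $|v_i|^2/n-1=s_i(f_i)$, where $f_i$ is a flag on the image of $\Delta_i$, the map $f\mapsto f_i$ is injective, and
$$s_i(g)=\sum_{r=0}^2\tfrac13\big(1+2\cos(2\phi_i-4\pi r/3)\big)\,\varepsilon(\mathrm{rot}^rg).$$
The angle $\phi_i$ does not depend on $f$.

The circulant matrix with these coefficients has eigenvalues $1$ and $e^{\pm2\sqrt{-1}\,\phi_i}$. It is orthogonal and preserves sums. Extend $s_i$ by $s_i=\varepsilon$ on the bonds that are not flags. Then $\sum_{\text{bonds}}s_i=\sum_{\text{bonds}}\varepsilon$ and $\sum_{\text{bonds}}s_i^2=S$. The first two claims follow from convexity, the Cauchy–Schwarz inequality and (3.2).

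At the crossing (3.1), the velocity jumps by $\mu\,j(g)$, where the flag $g$ depends injectively on $f$. This jump contributes $(\mu-i)j(g)$ to $\bar v-v_0$, and at most $\sqrt{i(\mu-i)}\,|j(g)|$ to $\mathrm{Var}_f^{1/2}$.

For each $\mu$, either set of weights has sum at most $\mu(\mu-1)/2$. These three numbers add up to $n-m$. Now apply the triangle inequality in $\ell^2(F_\lambda)$ and Lemma 3.1. ∎

Call $(f,\lambda)$ *straight* if $f\in F_\lambda$ and $|\bar v-v_0|<h_*/2$.

**Lemma 3.3.** *Distinct straight pairs $(f,\lambda)$ give distinct ordered pairs $(x,x+\bar v)$.*

*Proof.* Fix $x$. It suffices to show that the vectors $v_0=k(y-x)+l(z-x)$ are at mutual distance at least $h_*$. For a single flag, this follows from the altitude bound.

Different flags at $x$ span disjoint half-open cones. Label two such vectors so that the counterclockwise angle from $v_0$ to $v_0'$ is at most $\pi$. The segment between them meets the line $\mathbb R(z-x)$. The distance from $v_0$ to that line is at least $kh_*$. ∎

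*Proof of Proposition 3.1.* Write $\mathcal T(Y)=\sum_{x\ne y\in Y}U(|x-y|^2)$ and $e=E_U(\Lambda)$.

In $\mathcal T(X^\circ)$, keep the bonds and the pairs of Lemma 3.3 for which $\Gamma_n(|\bar v|^2)>0$. By (U3), the latter are pairs of distinct points and are not bonds. All discarded terms are nonnegative.

The positive part $\Gamma_n^+$ has Lipschitz constant $2\sqrt{K_nM_n}\le K_n/3+3M_n$. By (3.3),
$$\Gamma_n^+(|\bar v|^2)\ge U(n)+nU'(n)\sigma_f-n^2K_n\sigma_f^2-(K_n/3+3M_n)\mathrm{Var}_f.$$
Omitting a pair that is not straight costs at most $M_n\le\frac{128}{19}M_n|\bar v-v_0|^2$.

Sum these inequalities using Lemma 3.2 and $|F_\lambda|\ge6N^\circ-(4m-1)D$, and use (U2) on the bonds. The coefficient of $\sum_{\text{bonds}}\varepsilon$ is
$$U'(1)+\sum_{\mathcal S}nU'(n)=\mathfrak p(U)/6=0.$$
We obtain
$$\begin{aligned}
\mathcal T(X^\circ)-N^\circ e&\ge(-U(1)-A_1)D+(0.011-A_2)S-A_3\sqrt{DS}\\
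&\ge2.4\cdot10^{-5}D+3\cdot10^{-3}S-3\cdot10^{-4}\sqrt{DS}\ \ge\ 10^{-5}(D+S).
\end{aligned}$$

It remains to undo the deletions. Suppose that $x$ has $\mu-1\ge1$ close points when it is deleted. The annulus $\frac78\le|y-x|^2\le\frac98$ splits into nine sectors of diameter less than $0.73<\sqrt{0.6}$. By the choice of $x$, each sector contains at most $\mu$ points. So (U1) gives
$$\sum_{y\ne x}U(|x-y|^2)\ge2.4\cdot10^{-3}(\mu-1)-9\mu\cdot1.3\cdot10^{-4}\ge0.$$
Thus $\mathcal T(X)\ge\mathcal T(X^\circ)$. Since $e\le6(U(1)+A_1)<-10^{-5}$, the proposition follows. ∎

## 4. A Fourier splitting of degree fifteen

From now on $u=t-1$. Put
$$\Pi(t)=\big((t-1)(t-3)(t-4)(t-7)\big)^2,\qquad \psi(t)=\frac{\Pi(t)}{1296u^2}\,e^{-au}.$$
We reserve a shallow well $w$ and a small positive tail $Y_0$:
$$w=-(\delta+\beta u)\psi,\qquad Y_0=8\cdot10^{-6}e^{-\tau t}.$$
Here $\delta=1.2\cdot10^{-4}$ and $\tau=0.439$. The parameter $\beta\in I=[4.75,\,8.76]\cdot10^{-4}$ will be chosen in Section 6.

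**Proposition 4.1.** *For each $\alpha>0$ there is a positive multiple $V$ of $V_\alpha$, with factor locally bounded in $\alpha$, such that for every $\beta\in I$,*
$$V=H+Y_0+\widehat G,\qquad H=w+\Pi h\,e^{-at},\qquad G=\Pi g\,e^{-at}.$$
*The functions $h,g$ are smooth and affine in $\beta$, and $H,G$ are Schwartz functions on the plane. Moreover:*

1. *$h(t)\ge10^{-6}(525t^3-4)$ for $t\ge0$.*
2. *$g(t)\ge g(0)$ for $t\ge0$.*
3. *On $t\ge7$, each of $H,G$ has the form $\Pi q\,e^{-at}$ with*
$$q>0,\qquad|tq'/q-7|\le\tfrac12,\qquad(\log q)''\ge-9/t^2,$$
*and $q\le5.4\cdot10^{-5}t^7$ for $t\ge9$.*

### 4.1. The polynomial identity

Let $(t_0,\dots,t_7)=(1,1,3,3,4,4,7,7)$ and $u_j=t_j-1$. Newton interpolation gives $\Phi=\sum_{j=0}^7d_j\pi_j+\Pi r$, where
$$\pi_j=\frac{\prod_{i<j}(t_i-t)}{u_2\cdots u_j},\qquad d_j=(-1)^ju_2\cdots u_j\,\Phi[t_0,\dots,t_j],\qquad r(t)=\Phi[t_0,\dots,t_7,t].$$
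Brackets denote divided differences, and empty products equal one.

**Lemma 4.1.** *For $0\le j\le7$ there are unique polynomials $h_j,g_j$ of degree at most $7$ with*
$$\pi_je^{-at}=\Pi h_je^{-at}+\big(\Pi g_je^{-at}\big)^{\wedge}. \tag{4.1}$$
*Their coefficients, multiplied by $10^6$, are within $0.1$ of the following entries.*

| | $1$ | $t$ | $t^2$ | $t^3$ | $t^4$ | $t^5$ | $t^6$ | $t^7$ |
|---|---|---|---|---|---|---|---|---|
| $h_0,g_0$ | 82.2 | 218.7 | 277.8 | 276.2 | 92.8 | 145.9 | −50.5 | 49.9 |
| $h_1$ | 119.4 | 260.8 | 296.1 | 267.9 | 92.2 | 129.2 | −42.4 | 43.0 |
| $h_2$ | 70.6 | 103.1 | 86.6 | 58.8 | 20.9 | 20.2 | −5.2 | 6.0 |
| $h_3$ | 106.3 | 119.2 | 80.8 | 44.8 | 15.5 | 11.5 | −2.4 | 3.1 |
| $h_4$ | 106.3 | 83.5 | 41.6 | 17.0 | 5.3 | 2.6 | −0.3 | 0.5 |
| $h_5$ | 141.7 | 75.9 | 27.6 | 8.6 | 2.3 | 0.8 | 0 | 0.1 |
| $h_6$ | 94.5 | 27.0 | 5.8 | 1.1 | 0.2 | 0 | 0 | 0 |
| $h_7$ | 110.2 | 15.7 | 2.2 | 0.3 | 0 | 0 | 0 | 0 |
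| $g_1$ | 22.3 | 116.2 | 182.9 | 208.4 | 67.9 | 122.3 | −44.7 | 43.0 |
| $g_2$ | 0.3 | −1.7 | 4.6 | 15.7 | 3.3 | 15.2 | −6.9 | 6.0 |
| $g_3$ | 0 | −0.3 | −0.4 | 4.8 | −0.5 | 7.1 | −3.9 | 3.1 |
| $g_4$ | 0 | 0 | 0 | 0.4 | −0.7 | 1.0 | −0.8 | 0.5 |
| $g_5$ | 0 | 0 | 0 | 0.2 | −0.2 | 0.2 | −0.2 | 0.1 |
| $g_6,g_7$ | 0 | 0 | 0 | 0 | 0 | 0 | 0 | 0 |

The computation is described in the Appendix.

### 4.2. The Newton coefficients of $V_\alpha$

As a function of $\gamma\ge0$, the divided difference of $e^{-\gamma u}$ at real nodes $u_0,\dots,u_j$ is $(-1)^j$ times the convolution of the functions $e^{-u_i\gamma}$.

Let $T_1=0$, and let $T_j$ be a sum of independent exponential random variables with rates $u_2,\dots,u_j$. Note that $\mathbb ET_j\le2$ for $j\le7$. For $\Phi=(A+Bu)e^{-\gamma u}$ we get
$$d_0=A,\qquad d_j=\mathbb E\big[(A(\gamma-T_j)-B)\,\mathbf 1_{T_j\le\gamma}\big]\quad(j\ge1). \tag{4.2}$$

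Define three boxes in $\mathbb R^8$:
$$\begin{aligned}
\mathcal B_0&=\tfrac1{3.2}\big(\{-1\}\times[3.62,3.69]\times[0,5.7]^6\big),\\
\mathcal B_1&=\{2\}\times\{-1.4\}\times[-0.48,0.6]\times[0,0.6]^5,\\
\mathcal B_2&=\{0\}\times\{1\}\times[-0.35,1]\times[-0.64,1]^5.
\end{aligned}$$

**Lemma 4.2.** *There is a positive multiple $V$ of $V_\alpha$, with locally bounded factor, having the following properties.*

1. *If $\alpha\ge a$, then $V=\Phi e^{-at}$ with $d\in\mathcal B_0$ and $r\ge0$.*
2. *If $\alpha<a$, then $\widehat V=\Phi e^{-at}$ with $d$ in the convex hull of $\mathcal B_1\cup\mathcal B_2$. Also $r(t)\ge r(0)$ on $[0,0.8]$, and $r(t)\ge r(0)-1.31\cdot10^{-4}$ for all $t\ge0$.*

*In both cases $|r|,|r'|,|r''|\le2.6\cdot10^{-4}$ for $t\ge7$.*

*Proof.* **Case 1: $\alpha\ge a$.** Put $\gamma=\alpha-a$ and
$$\eta={\sum_\Lambda}'t(t-1)e^{-\alpha t}\Big/{\sum_\Lambda}'te^{-\alpha t}.$$
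Then $V_\alpha$ is a positive multiple of $(\eta-\alpha^{-1}-u)e^{-\alpha t}$. We have $\eta\le\sum_{\mathcal S}n(n-1)e^{-\alpha(n-1)}$. Evaluating at $\alpha=a$ gives $\alpha\eta\le0.0163$ and $\alpha^2\eta\le0.059$.

We may therefore take
$$\Phi=-\tfrac1{3.2}\big(1+(a'+\gamma)u\big)e^{-\gamma u},\qquad a'=a+\frac{\alpha^2\eta}{1-\alpha\eta}\in[3.62,3.69].$$
By (4.2), $3.2\,d_j=\mathbb E[(a'+T_j)\mathbf 1_{T_j\le\gamma}]$, so $d\in\mathcal B_0$. One more convolution, with a positive kernel, gives $r\ge0$.

**Case 2: $\alpha<a$.** Put $\alpha'=a^2/\alpha=a+\gamma$. Then $\widehat V_\alpha$ is a positive multiple of $(c'+t)e^{-\alpha't}$. By (2.1) and $\mathfrak p(V_\alpha)=0$,
$$c'=\frac{\sum'_\Lambda t(\alpha't-2)e^{-\alpha't}}{1-\sum'_\Lambda(\alpha't-1)e^{-\alpha't}}>0.$$
Let $p=1/(1+c')$ and $\Phi_0=(1+pu)e^{-\gamma u}$.

The function $c'e^{\alpha'}/(\alpha'-2)$ decreases in $\alpha'$, and $c'<0.454$ at $\alpha'=a$. Hence
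$$\Phi_0(0)\le c'e^\gamma\le0.46+0.28\gamma. \tag{4.3}$$
Keeping only the first shell in $c'$ gives
$$1-p\ge\frac{6(\alpha'-2)}{e^{\alpha'}-6}\ge0.3(1+0.6\gamma)e^{-1.2\gamma}\ge0.3-0.2\gamma.$$
Thus $\kappa:=\gamma-p+0.7$ satisfies $\kappa\ge0.8\gamma$ and $\gamma\le\kappa+0.3$.

For $\Phi_0$, formula (4.2) gives $d_0=1$, $d_1=\kappa-0.7$ and $d_j\le\gamma\le\kappa+0.3$. Since $1-e^{-2\gamma}\le0.2+0.9\gamma$,
$$d_2=\gamma-(\tfrac12+p)(1-e^{-2\gamma})\ge-0.24-0.28\gamma\ge-0.24-0.35\kappa.$$

For $j\ge3$, the density of $T_j$ is at most $2/e$, and
$$\mathbb P(T_j\le\gamma)\le1-(1+2\gamma)e^{-2\gamma}\le0.6\gamma.$$
So $d_j\ge-\min\{1/e,\,0.6p\gamma\}$. Separating the cases $\gamma\le0.75$ and $\gamma\ge0.75$, we get $d_j\ge-0.51\gamma\ge-0.64\kappa$. Therefore $\Phi=\Phi_0/(\kappa+\frac12)$ has $d$ in the stated convex hull.

To bound $r$, let $\chi(t)$ be the divided difference of $e^{-\gamma t}$ at $t_0,\dots,t_7,t$. The convolution formula gives
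$$\chi(t)\ge e^{-\gamma t}\chi(0),\qquad 0\le\chi(0)\le1/\Pi(0)=1/7056.$$
By Leibniz's rule for divided differences,
$$r(t)-r(0)\ge(\Phi(t)-\Phi(0))\,\chi(0).$$
By (4.3), $\Phi(0)\le0.92$, which gives the bound for all $t$. Moreover $\Phi_0(0.8)\ge0.8e^{\gamma/5}\ge\Phi_0(0)$. Since $\Phi$ is log-concave, $\Phi\ge\Phi(0)$ on $[0,0.8]$.

**The tail.** In either case, apply (4.2) with $k+1$ further nodes at $t\ge7$. For $k\le2$ this gives $|r^{(k)}(t)|\le2\,k!/(1296u^{k+1})$. ∎

### 4.3. Proof of Proposition 4.1

Write $-w=\Phi_we^{-at}$. Then $\Phi_w$ is a polynomial of degree $7$ with double zeros at $3,4,7$. Letting $\gamma\to\infty$ in (4.2), with the value and slope at $t=1$ fixed, gives its Newton coefficients:
$$d_0=e^a\delta<0.0046,\qquad d_j=-e^a(\beta-2\delta+\delta\,\mathbb ET_j)\in[-0.033,0]\quad(j\ge1).$$

Write $-\widehat Y_0=\Phi_Ye^{-at}$. Then $\Phi_Y=-Ae^{-\gamma t}$ with $0<A<10^{-4}$ and $26<\gamma<27$. Its Newton coefficients have modulus below $10^{-13}$. Its remainder is increasing, and on $t\ge7$ the remainder and its first two derivatives also have modulus below $10^{-13}$.

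Apply (4.1) to the Newton polynomials of $\Phi_w$ and, in Case 1, of $\Phi$. Apply the Fourier transform of (4.1), which exchanges $h_j$ and $g_j$, to those of $\Phi_Y$ and, in Case 2, of $\Phi$. This gives
$$V-w-Y_0=\Pi(\mathfrak h+r_1)e^{-at}+\big(\Pi(\mathfrak g+r_2)e^{-at}\big)^\wedge.$$
Here $r_1,r_2$ collect the remainders. The polynomials $\mathfrak h,\mathfrak g$ are combinations of rows of the table. Set $h=\mathfrak h+r_1$ and $g=\mathfrak g+r_2$.

Take extreme values over the boxes, one column at a time, allowing an error of $0.1$ in every entry. The coefficients, multiplied by $10^6$, obey these bounds.

| | $1$ | $t$ | $t^2$ | $t^3$ | $t^4$ | $t^5$ | $t^6$ | $t^7$ |
|---|---|---|---|---|---|---|---|---|
| $\mathfrak h\ge$ | −4 | 90 | 160 | 184 | 58 | 93 | −59 | 30 |
| $\mathfrak g\ge$ | −300 | 14 | 92 | 140 | 41 | 86 | −59 | 30 |
| $\mathfrak h,\mathfrak g\le$ | 1300 | 1000 | 700 | 460 | 160 | 170 | −29 | 54 |

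(1) We have $r_1\ge0$ and $30t^2-59t\ge-30$. Hence
$$10^6h+4\ge90t+160t^2+184t^3+58t^4+63t^5\ge\big(2\sqrt{90\cdot63}+2\sqrt{160\cdot58}+184\big)t^3\ge525t^3.$$

(2) In the same way,
$$10^6(\mathfrak g(t)-\mathfrak g(0))\ge14t+92t^2+140t^3+41t^4+56t^5.$$
This exceeds $170$ for $t\ge0.8$. Lemma 4.2(2) and the monotonicity of the remainder of $\Phi_Y$ now give $g\ge g(0)$.

(3) For $t\ge7$, the function $q$ differs from $\mathfrak h$ or $\mathfrak g$ by at most $3\cdot10^{-4}$, together with two derivatives. Write $q=c_7t^7(1+\xi)$, where $c_7$ is the leading coefficient. The table gives
$$1+\xi\ge0.71,\qquad|t\xi'|\le0.32,\qquad t^2\xi''\ge-0.58.$$
These imply the first three bounds. For $t\ge9$, the term $-29t^6$ dominates all lower terms, which gives the last one. ∎

## 5. Correction of the Fourier tail

The function $G$ has double zeros at $1,3,4,7$, but is positive at larger norms. We now subtract a small correction.

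**Proposition 5.1.** *There is a real Schwartz function $W$, affine in $\beta$, such that $G_*=G-\widehat W$ vanishes to second order at every positive norm, $G_*(0)=G(0)$, and $G_*\ge0$ whenever $G\ge0$. For $t>0$,*
$$|W|\le\min\{3.9\cdot10^{-4},\ 1.01\cdot10^{-5}t^{-3/2}\},\quad|W'|\le8.4\cdot10^{-5}t^{-2},\quad|W''|\le7.9\cdot10^{-4}t^{-5/2}. \tag{5.1}$$
*Moreover*
$$|W|\le Y_0,\quad|W''|\le2.4\cdot10^{-4}e^{-\tau t}\quad(t\ge\tfrac52),\qquad|W'|\le3.5\cdot10^{-5}e^{-\tau t}\quad(t\ge3). \tag{5.2}$$

*Proof.* **Step 1: construction.** The function
$$\varphi(t)=1-2\cos\tfrac{\pi(t-2)}3+2\cos\tfrac{\pi(t-2)}2$$
has simple zeros exactly on $\mathcal N$. Put $P=\varphi^2$ and $Z=Ge^{t/3}$. For $n\in\mathcal N$ with $n\ge9$, the principal part of $Z/P$ at $n$ is
$$R_n=\frac{c_n}{(t-n)^2}+\frac{c_n'}{t-n},\qquad c_n=\frac{Z(n)}{\varphi'(n)^2},\qquad\frac{c_n'}{c_n}=\frac{Z'}Z(n)-\frac{\varphi''}{\varphi'}(n).$$

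Proposition 4.1(3) gives the following bounds. The last three columns are in units of $10^{-8}$.

| $n$ | $\varphi'(n)^2$ | $\varphi''/\varphi'$ | $Z'/Z$ | $Z(n)\le$ | $c_n\le$ | $\lvert c_n'\rvert\le$ |
|---|---|---|---|---|---|---|
| 9 | 24.556 | 0.221 | −0.533 ± 0.056 | 792 | 32.3 | 26.5 |
| 12 | 3.290 | −2.116 | −1.657 ± 0.042 | 20.7 | 6.3 | 3.2 |
| 13 | 1.763 | 0.826 | −1.834 ± 0.039 | 3.59 | 2.04 | 5.52 |

In the same units, $\sum_{n\ge15}c_n\le0.05$ and $\sum_{n\ge15}|c_n'|\le0.08$. Note that $c_9'<0$. Define
$$\widehat W=e^{-t/3}B,\qquad B=P\Big(\sum_{n\ge9}R_n-C\Big),\qquad C=3\cdot10^{-7}.$$
Then
$$G_*=e^{-t/3}P\Big(\frac ZP-\sum_{n\ge9}R_n+C\Big)$$
has the stated zeros, and $G_*(0)=G(0)$.

**Step 2: positivity.** Assume $G\ge0$. On $[0,7]$ the table gives $\sum R_n\le2.4\cdot10^{-7}<C$.

For $t\ge7$, choose a node $n$ as follows. Take $n=9$ on $[7,11.2]$, take $n=12$ on $[11.2,12.55]$, and take the nearest node $n\ge13$ otherwise. Between $t$ and $n$,
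$$\Big(\log\frac{(t-n)^2Z}P\Big)''=(\log q)''+\sum_{k\in\mathcal N\setminus\{1,3,4,7,n\}}\frac2{(t-k)^2}>0.$$
Indeed, on $[7,11.2]$ the terms $k=0,12,13,15$ add up to more than $9/t^2$. Beyond $11.2$, some term is at least $2/9$.

So $(t-n)^2Z/P$ is convex there and lies above its tangent at $n$. This says $Z/P\ge R_n$. In the three cases, the table bounds $\sum_{k\ne n}R_k$ by $18$, $29.5$ and $29.7$ times $10^{-8}$. Each bound is below $C$, so $G_*\ge0$.

**Step 3: the transform.** We have $P=\sum_{|j|\le6}P_je^{iy_jt}$ with $y_j=j\pi/6$, where
$$|P_j|=5,2,2,2,1,2,1\quad\text{for}\quad|j|=0,\dots,6.$$
Since $P(n)=P'(n)=0$,
$$\frac P{t-n}=i\sum_jP_je^{iy_jn}\int_0^{y_j}e^{iy(t-n)}dy,\qquad\frac P{(t-n)^2}=-\sum_jP_je^{iy_jn}\int_0^{y_j}(y_j-y)e^{iy(t-n)}dy.$$

Thus $B=\int_{-\pi}^\pi e^{iyt}d\mu(y)$ for a finite complex measure $\mu$. From $\sum c_n\le4.1\cdot10^{-7}$ and $\sum|c_n'|\le3.6\cdot10^{-7}$ we get
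$$\int|y|^kd|\mu|\le10^{-7}\sum_j|P_j|\Big(3|y_j|^k+\frac{3.6|y_j|^{k+1}}{k+1}+\frac{4.1|y_j|^{k+2}}{(k+1)(k+2)}\Big).$$
Put $z=\frac13-iy$. The cases $k=0$ and $k=2$ give
$$\int d|\mu|\le3.5\cdot10^{-5},\qquad\int|z|^2d|\mu|\le6.2\cdot10^{-5}.$$

Now $W=\int(a/z)e^{-a^2t/z}d\mu$, so $|W|\le3a\int d|\mu|$. The decay rate $s=\operatorname{Re}(a^2/z)=a^2/(3|z|^2)$ is at least $\tau$. Therefore
$$|W^{(k)}(t)|\le6.2\cdot10^{-5}a^{k-2}\sup_{s\ge\tau}\,(3s)^{(k+3)/2}e^{-st}.$$
Maximizing over all $s>0$ gives (5.1). The right side multiplied by $e^{\tau t}$ is nonincreasing in $t$. So (5.1) at $t=\frac52$ and $t=3$ gives (5.2). ∎

## 6. Proof of Theorem 2.1

Put $Y=Y_0+W$ and $U=H+Y$. Then
$$V=U+\widehat G_*.$$
By Lemma 2.1, it is enough to find $\beta\in I$ for which $G(0)=0$, $G\ge0$, and $U$ satisfies the hypotheses of Proposition 3.1.

Since $1296e^{-a}=34.447\ldots$, Proposition 4.1(1) gives
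$$H\ge w+u^2\psi\,(0.018t^3-1.4\cdot10^{-4}). \tag{6.1}$$

**Step 1: signs outside the well.** For $u\ge\frac18$ we have $\delta+\beta u\le(64\delta+8\beta)u^2$. Hence $H\ge0.007\,\psi u^2t^3$ there.

The function $\psi u^2t^{9/2}$ is log-concave on $[\frac98,\frac52]$ and exceeds $5\cdot10^{-3}$ at both ends. By (5.1), $H\ge|W|$ on this interval. For $t\ge\frac52$, both $H$ and $Y$ are nonnegative.

For $t\le\frac78$, inequality (6.1) gives
$$H/\psi\ge0.018u^2t^3+10^{-4}(4.75|u|-1.4u^2-1.2).$$
The first term is log-concave. The second term and $\psi$ both decrease in $t$. Evaluating at endpoints gives:

| $t\in$ | $H/\psi\ge$ | $\psi\ge$ | $\lvert W\rvert\le$ |
|---|---|---|---|
| $[0,0.3]$ | $1.4\cdot10^{-4}$ | 43 | $3.9\cdot10^{-4}$ |
| $[0.3,0.6]$ | $2.8\cdot10^{-4}$ | 8.9 | $6.2\cdot10^{-5}$ |
| $[0.6,\frac78]$ | $1.2\cdot10^{-4}$ | 1 | $2.2\cdot10^{-5}$ |

So $U\ge0$ outside $[\frac78,\frac98]$, and $U\ge2.4\cdot10^{-3}$ on $[0,0.6]$.

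**Step 2: the well.** We have $H(1)=-\delta$. By (5.1),
$$-1.25\cdot10^{-4}\le U(1)\le-1.04\cdot10^{-4}.$$
On $[\frac78,\frac98]$, the coefficient of $u^2$ in (6.1) is decreasing and exceeds $0.0125$.

On the same interval, $L=-\psi'/\psi$ is increasing, $L\le5.74$, $\psi\le2.01$ and $\delta+\beta u>0$. Thus
$$w''\ge\psi L\big(2\beta-L(\delta+\beta/8)\big)\ge-9.4\cdot10^{-4}.$$
Also $Y''\ge-1.11\cdot10^{-3}$ by (5.1). Taylor's formula now gives (U2).

**Step 3: the distant shells.** We construct tangent parabolas for $Y$ and $H$ separately, and add them.

Let $n\ge3$ be a norm. By (5.2),
$$0\le Y(n)\le1.6\cdot10^{-5}e^{-\tau n},\qquad|Y'(n)|\le3.9\cdot10^{-5}e^{-\tau n}.$$
Take $K=1.5\cdot10^{-4}e^{-\tau n}$. The corresponding parabola lies below $Y$ for $|t-n|\le\frac12$, and is negative elsewhere. Its maximum is at most $1.86\cdot10^{-5}e^{-\tau n}$.

For $H$, take the zero function at $n=3,4,7$. For larger $n$, Proposition 4.1(3) gives
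$$H(9)\le3.95\cdot10^{-7},\qquad\sum_{\mathcal S,\ n\ge12}n^2H(n)\le7.1\cdot10^{-7}.$$
It also gives $|H'(9)|\le H(9)$, $|H'(n)|\le aH(n)$, and $(\log H)''\ge-2.4$ on $t\ge8$. Since $e^v\ge1+v$,
$$H(t)\ge H(n)+H'(n)(t-n)-1.2H(n)(t-n)^2\qquad(n\ge9,\ |t-n|\le1).$$

Take $K=2H(9)$ at $n=9$, and $K=5H(n)$ for $n\ge12$. These parabolas are nonpositive for $|t-n|\ge1$. Their maxima are at most $1.125H(9)$ and $1.66H(n)$.

The sum of the two parabolas is nonpositive for $t\le\frac52$, and lies below $U$ for $t\ge\frac52$. To evaluate the $A_i$, we use the following sums.

| weight | $n$ | $4m-1$ | $n^2$ | $(n-m)^2$ | $n\sqrt{4m-2}$ |
|---|---|---|---|---|---|
| $\sum_{\mathcal S}\text{weight}\cdot e^{-\tau n}\le$ | 2.5 | 4.6 | 13.7 | 4.3 | 7 |

With the contribution of $Y$ listed first, we obtain
$$A_1\le7.36\cdot10^{-5}+4.5\cdot10^{-6},\quad A_2\le6.85\cdot10^{-3}+9.3\cdot10^{-4},\quad A_3\le2.73\cdot10^{-4}+1.3\cdot10^{-5}.$$
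This proves (U3). Likewise
$$\sum_{\mathcal S}n|U'(n)|\le1.02\cdot10^{-4}. \tag{6.2}$$

**Step 4: the choice of $\beta$.** Steps 1–3 hold for every $\beta\in I$. We have
$$\tfrac16\mathfrak p(U)=(a+2)\delta-\beta+Y'(1)+\sum_{\mathcal S}nU'(n).$$
By (5.1) and (6.2), the last two terms have total modulus less than $1.9\cdot10^{-4}$. As $\beta$ runs over $I$, the quantity $(a+2)\delta-\beta$ covers $[-2,2]\cdot10^{-4}$. So $\mathfrak p(U)=0$ for some $\beta\in I$.

For this $\beta$, inequality (6.2) gives $|U'(1)|\le1.02\cdot10^{-4}$. Step 2 then gives $U\ge-1.3\cdot10^{-4}$, which completes (U1).

Finally, (2.1) and the double zeros of $G_*$ give
$$0=\mathfrak p(V)-\mathfrak p(U)=\mathfrak p(\widehat G_*)=-G_*(0)=-G(0).$$
By Proposition 4.1(2), $G\ge0$. Hence $G_*$ is nonnegative and vanishes on $\Lambda$. ∎

## 7. Proofs of Theorems 1.1–1.3

Define
$$Q_X(\alpha)=\frac{\mathcal E_{\gamma_\alpha}(X)-\theta(\alpha)}{J(\alpha)}.$$
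Theorem 2.1 says exactly that
$$Q_X'(\alpha)\ge c(\alpha)\,\mathcal D(X)/N>0. \tag{7.1}$$

*Proof of Theorem 1.3.* After a dilation, we may assume that $\varrho_X(\alpha)=2/\sqrt3$ at the point under consideration. Then $Q_X(\alpha)=0$. Differentiating the identity
$$\mathcal E_{\gamma_\alpha}(X)=\theta\Big(\frac{2\alpha}{\sqrt3\,\varrho_X(\alpha)}\Big)$$
at this point gives $\varrho_X'/\varrho_X=Q_X'>0$. ∎

**Lemma 7.1.** *If $\rho>0$ and $X_N\subset\Omega_{N,\rho}$, then $\liminf_N\varrho_{X_N}(\alpha_0)\ge\rho$ for every $\alpha_0>0$.*

*Proof.* We have
$$\sum_{x,y\in X_N}e^{-\alpha|x-y|^2}=\frac{4\alpha}\pi\int\Big(\sum_{x\in X_N}e^{-2\alpha|v-x|^2}\Big)^2dv.$$
Apply the Cauchy–Schwarz inequality on the $R$-neighbourhood of $\Omega_{N,\rho}$. Letting $N\to\infty$ and then $R\to\infty$ gives
$$\liminf_N\mathcal E_{\gamma_\alpha}(X_N)\ge\pi\rho/\alpha-1.$$

Fix $\rho'<\rho$. As $\alpha\to0$ we have $e_{\gamma_\alpha}(\rho')\sim\pi\rho'/\alpha$. So there is $\alpha<\alpha_0$ with $\varrho_{X_N}(\alpha)\ge\rho'$ for all large $N$. Theorem 1.3 finishes the proof. ∎

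*Proof of Theorem 1.2.* Given $X$, put $\rho_0=\varrho_X(\alpha_0)$. By Theorem 1.3, the difference $\mathcal E_{\gamma_\alpha}(X)-e_{\gamma_\alpha}(\rho_0)$ has the sign of $\alpha-\alpha_0$. Integrating against $\nu$ gives
$$\mathcal E_V(X)\ge e_V(\varrho_X(\alpha_0)).$$
This proves the first assertion. With Lemma 7.1 and the continuity of $e_V$, it also gives the lower bound for $\mathcal M_V$.

For the upper bound, let $\rho'>\rho$ and take $N$ points of $\Lambda_{\rho'}$ filling a smaller dilate of $\Omega$. Their energy tends to $e_V(\rho')$, because the lattice sum converges absolutely.

Now suppose that the infimum is attained at $\rho_1$, and rescale so that $\Lambda_{\rho_1}=\Lambda$. The number $\varpi=\int J\,d\nu=\rho_1e_V'(\rho_1)$ is nonnegative, and it vanishes unless $\rho_1=\rho$. With $Q=Q_{X_N}$,
$$\mathcal E_V(X_N)-e_V(\rho_1)=\int\big(Q(\alpha)-Q(\alpha_0)\big)J(\alpha)\,d\nu(\alpha)+\varpi\,Q(\alpha_0).$$

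By Lemma 7.1, the last term has nonnegative lower limit. By (7.1) and admissibility, the integral is at least $c_V\mathcal D(X_N)/N$, with $c_V>0$ independent of $N$. If the left side tends to zero, it follows that $\mathcal D(X_N)=o(N)$. Lemma 2.2 concludes. ∎

*Proof of Theorem 1.1.* The potential (1.1) corresponds to
$$d\nu=\Big(\frac{\alpha^{s_1-1}}{\Gamma(s_1)}-b\,\frac{\alpha^{s_2-1}}{\Gamma(s_2)}\Big)d\alpha,$$
so it is admissible. The function $e_V$ decreases on $(0,\rho_*]$ and increases on $[\rho_*,\infty)$. Theorem 1.2 gives all three assertions. ∎

## 8. Appendix: the computation in Lemma 4.1

Let $\epsilon=1/(2a)=\sqrt3/(4\pi)$. Define monic Laguerre polynomials by $\ell_{-1}=0$, $\ell_0=1$ and
$$\ell_{k+1}=(t-(2k+1)\epsilon)\ell_k-k^2\epsilon^2\ell_{k-1}.$$
Then $\ell_ke^{-at}$ is a Fourier eigenfunction with eigenvalue $(-1)^k$. Identity (4.1) is therefore equivalent to
$$\pi_j-\Pi(h_j-g_j)\in\operatorname{span}(\ell_0,\ell_2,\dots,\ell_{14}),\qquad\pi_j-\Pi(h_j+g_j)\in\operatorname{span}(\ell_1,\ell_3,\dots,\ell_{15}).$$
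In each span, one must find the polynomial congruent to $\pi_j$ modulo $\Pi$.

Let $v_i$ be the coordinates in the basis $\prod_{r<i}(t-t_r)$, with $t_r=0$ for $r\ge8$. Multiplication by $t$ replaces $v_i$ by $v_{i-1}+t_iv_i$, so the recurrence can be run in these coordinates. The entries $v_0,\dots,v_7$ give the remainder modulo $\Pi$. The entries $v_8,\dots,v_{15}$ are the coefficients of the quotient.

Eliminating $\ell_0,\ell_2,\ell_4$ leaves the five functionals
$$v_1-1.448671v_2+2.108034v_3,\qquad v_3-5.794684v_4,\qquad v_5,\qquad v_6,\qquad v_7.$$
Their values on $\ell_6,\ell_8,\dots,\ell_{14}$, rounded for display, are
$$\begin{pmatrix}57.079&49.869&-143.32&370.15&-907.37\\-188.32&-1372.8&171.87&2134.8&-7491.7\\11.038&228.87&673.40&-2455.4&9375.1\\1&141.90&4136.3&51450&281960\\0&21.179&1885.8&55419&670700\end{pmatrix}.$$

Eliminating $\ell_1,\ell_3,\ell_5$ leaves
$$v_0-0.862168v_1+0.221807v_2-0.177336v_3,\quad v_2-3.759510v_3+6.446592v_4,\quad v_4-8.554194v_5,\quad v_6,\quad v_7.$$
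Their values on $\ell_7,\ell_9,\dots,\ell_{15}$ are
$$\begin{pmatrix}-6.5366&5.3363&-9.0435&44.297&-269.06\\587.44&1949.8&-4407.4&12251&-49779\\-418.32&-4373.1&2179.5&8561.6&-42989\\16.246&869.92&16002&136630&347310\\1&239.31&11424&217170&1487300\end{pmatrix}.$$

The determinants are approximately $-1.22\cdot10^{18}$ and $3.28\cdot10^{19}$. This gives existence and uniqueness, and every coefficient of $h_j,g_j$ is an explicit element of $\mathbb Q(\epsilon)$. Solving the two systems gives the table. For example,
$$\begin{aligned}1-2\Pi h_0\approx{}&1.29051\ell_1-1.31519\ell_3+0.496699\ell_5-0.122484\ell_7\\&+0.0111067\ell_9-0.00734561\ell_{11}+0.00105766\ell_{13}-0.0000997170\ell_{15}.\end{aligned}$$

The evaluation was carried out in seven- to eight-digit decimal arithmetic, not in interval arithmetic. The lowest coefficients of a quotient suffer cancellation in long division, and are better obtained by dividing power series at $t=0$. The quotients for $j=0,1,2$ were computed both ways and agree where both methods are accurate. The constant terms were also compared with the identities (2.1).
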